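\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\cD{{\mathcal D}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\ee{{\mathrm e}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Algebraic relations among translates of theta]
{Algebraic relations among translates of a theta function,
the Toda lattice, and Jacobians}
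\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
H.F. Baker asked in 1903 to what extent the properties of a sigma
function depend on the form of the equations that it satisfies.
The known characterizations of Jacobians by soliton equations
start from one specific bilinear equation.
In this paper, we allow an arbitrary polynomial equation.
We show that if $k$ translates and derivatives of a Riemann theta
function of $g$ variables are algebraically dependent, and the steps and
directions involved are Zariski dense, then the singular locus
of the theta divisor has dimension at least $g-k+2$. The bound is sharp.
It follows that any algebraic relation between the two Abelian
functions which enter the Toda lattice characterizes hyperelliptic
Jacobians. We then prove a non-linear trisecant theorem: an
indecomposable principally polarized abelian variety of dimension at
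least five is a Jacobian if and only if six translates of its theta
function, with dense steps spanning a group of rank at least two, are
algebraically dependent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kodama, Matsutani and Previato \cite{KMP} solved the Toda lattice in
every genus by means of an addition formula for the hyperelliptic sigma
function. They point out that the same formula, in the versions of
Baker and Fay, lies behind the KdV and KP equations and the trisecant
identity. They also recall a problem of Baker \cite{Ba}: to explain
from the equations alone why $\sigma$ has its known properties, and to
decide how much the form of the equations matters.

For particular equations much is known. The theta function of an
indecomposable principally polarized abelian variety $(A,\Theta)$ of
dimension $g$ comes from a curve if it solves the KP equation (Shiota
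\cite{Sh}), or if it satisfies one trisecant identity
\begin{equation}\label{eq:trisecant}
 \sum_{i=1}^3\gamma_i\,\theta(z+a_i)\,\theta(z-a_i)=0 .
\end{equation}
The latter is Welters' conjecture, proved by Debarre \cite{D2} when the
differences of the $a_i$ generate a dense subgroup, and by Krichever
\cite{Kr} in general. Earlier, Beauville and Debarre \cite{BD1} had
shown that either equation implies the Andreotti--Mayer condition
$\dim\Sing\Theta\ge g-4$ \cite{AM}, and Debarre \cite{D1} related longer
bilinear identities to $\Sing\Theta$ under additional hypotheses.
Grushevsky \cite{Gr} treated the two-dimensional Toda equation; see
\cite{GS} for the recent solution of the related $\Gamma_{00}$
conjecture. In all of these results the equation is assumed to be
bilinear.

We show here that the form of the equation need not be prescribed.
It is enough to know its \emph{length}, namely the number of translates
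and derivatives of $\theta$ that it involves (Definition
\ref{def:stencil}). Our main results are the following.
\begin{enumerate}
\item Any polynomial differential-difference equation of length $k$,
with constant coefficients and dense steps and directions, forces
$\dim\Sing\Theta\ge g-k+2$ (Theorem \ref{thm:sing}).
\item For $g\ge5$, an indecomposable $(A,\Theta)$ is a Jacobian if and
only if six translates of $\theta$, with dense steps spanning a group of
rank at least two, satisfy some polynomial relation
(Theorem \ref{thm:six}).
\end{enumerate}
On a simple abelian variety, density only means that no step is a
torsion point. The Toda equation has length five. Hence (1), together
with the recent classification of theta divisors singular in dimension
$g-3$ \cite{MP,HJ}, gives a converse to the construction of \cite{KMP}
in which the equation is left unspecified (Corollary \ref{cor:toda}).

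To sketch the method, we differentiate the equation and obtain, at each
point of $A$, a singular linear combination of the functions involved.
Its coefficients lie on a projective variety $X$, dual to the equation,
on which the period lattice acts. We reach a fixed point of this action
by cutting with invariant hyperplanes, and a fixed point gives a
singular point of $\Theta$. For six translates, $X$ contains planes.
A suitable plane produces a multiplier ideal whose twists by $2\Theta$
have no higher cohomology, and we conclude by the theorems of
Meng--Popa, Huang--Jiang, Pareschi--Popa, Casalaina-Martin--Popa--Schreieder
and Chen quoted in Theorem \ref{thm:GV}. The combination of multiplier
ideals with generic vanishing goes back to Ein and Lazarsfeld \cite{EL},
and loci along which translates of $\Theta$ have dependent gradients
were studied by Ciliberto and van der Geer \cite{CvG}.

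\section{Genus-one case and the Toda lattice}

In this Section, we illustrate the mechanism on two classical equations.

For $g=1$, the relation between $\wp$ and $\wp'$ is a polynomial
equation in $\theta,\theta',\theta'',\theta'''$, of length $4=g+3$.
Such an equation exists in every dimension: for any vector $v$, the
$g+1$ Abelian functions
$\partial_v^2\log\theta,\ldots,\partial_v^{g+2}\log\theta$ are
algebraically dependent. Only shorter equations can therefore be
expected to carry information.

For a hyperelliptic Jacobian, the identity which solves the Toda
lattice \cite[\S\S4--5]{KMP} reads
\begin{equation}\label{eq:toda}
 \theta\,\partial_v^2\theta-(\partial_v\theta)^2-\kappa\theta^2
 =\gamma\,\theta(z+c)\,\theta(z-c),\qquad \gamma\ne0 .
\end{equation}
Here $c$ is the difference of a point of the curve and its conjugate,
and $v$ is the tangent vector at that point. Where the three equations
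$\theta=\partial_v\theta=\partial_v^2\theta=0$ hold, the left-hand side
vanishes to order two. If $\theta(z-c)\neq0$ there, then
$z+c\in\Sing\Theta$. This suggests the bound $g-3$. It is not yet a
proof, since all five functions could vanish together. We shall remove
this difficulty by working on the graph of the gradient of the equation.

\section{The abelian variety $A$ and its theta function}

In this Section, we fix the notation and define the class of equations
to be considered.

\subsection{Geometrical setting}
Let $A=\CC^g/\Lambda$ with $\Lambda=\ZZ^g+\tau\ZZ^g$, and let $\theta$
be the Riemann theta function, with divisor $\Theta$. For
$\omega=m+\tau n\in\Lambda$,
\begin{equation}\label{eq:trans}
 \theta(z+\omega)=\exp\big(\ell_\omega(z)-\pi i\,{}^tn\tau n\big)\,\theta(z),
 \qquad \ell_\omega(z):=-2\pi i\,{}^tnz .
\end{equation}
For $b\in\CC^g$ we write $\theta_b(z):=\theta(z+b)$ and denote its
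divisor by $\Theta_b$. The line bundle $P_b:=\cO_A(\Theta_b-\Theta)$ is
flat, with multiplier $\chi_b(\omega):=\ee^{\ell_\omega(b)}$.

We call a point $b$ \emph{dense} if the image of $\ZZ b$ is Zariski
dense in $A$, and a direction $v$ \emph{dense} if the image of $\CC v$
is. Non-zero multiples of a dense point are dense.

Let $\nu:C\to A$ be a non-constant map from a smooth projective curve.
If $\nu^*P_b=\cO_C(\sum n_jp_j)$, we put
$\alpha_\nu(b):=\sum n_j\nu(p_j)\in A$.

\begin{lemma}\label{lm:curve}
If $b$ is a dense point, then $\alpha_\nu(b)\ne0$; in particular
$\nu^*P_b$ is non-trivial. If $v$ is a dense direction, the cocycle
$\omega\mapsto\ell_\omega(v)$ has non-zero class in $H^1(C,\cO_C)$.
\end{lemma}

\begin{proof}
The map $\alpha_\nu$ is the endomorphism associated with the cycles
$\nu_*C$ and $\Theta$. Its trace is $\pm2\deg\nu^*\Theta\neq0$
\cite[\S11.6]{BL}, so its kernel is a proper closed subgroup. This
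subgroup contains no dense point and is tangent to no dense direction.
The cocycle represents the derivative of $t\mapsto P_{tv}$, so its
vanishing on $C$ would give $d\alpha_\nu(v)=0$.
\end{proof}

\subsection{Differential-difference equations}
We consider functionals $D(u)=\sum_b(p_b(\partial)u)(b)$ on entire
functions, where the sum is finite and the $p_b$ are polynomials. They
are multiplied by functions according to $(hD)(u)=D(hu)$. We denote
evaluation at $b$ by $\delta_b$, and put
$\theta_D(z):=D(\theta(z+\,\cdot\,))$.

\begin{definition}\label{def:stencil}
A \emph{stencil of length $k$} is a $k$-dimensional space $\cD$ of such
functionals which is stable under multiplication by entire functions.
It is \emph{dense} if
\begin{enumerate}
\item $b-b'$ is a dense point whenever $\delta_b,\delta_{b'}\in\cD$ and
$b\ne b'$;
\item $v$ is a dense direction whenever $\delta_b\circ\partial_v\in\cD$
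and $v\neq0$.
\end{enumerate}
We say that $\theta$ \emph{satisfies an equation on $\cD$} if the $k$
entire functions $\theta_D$, for $D$ in a basis of $\cD$, are
algebraically dependent over $\CC$.
\end{definition}

Thus a stencil is the dual of the ring of functions on a subscheme of
length $k$ in $\CC^g$. It has a substencil of codimension one, and the
stencils of length one are the lines $\CC\delta_b$.

\begin{example}\label{ex:stencil}
Equation (\ref{eq:trisecant}) has the stencil spanned by the six
$\delta_{\pm a_i}$. Equation (\ref{eq:toda}) has the stencil spanned by
$\delta_0$, $\delta_0\circ\partial_v$, $\delta_0\circ\partial_v^2$ and
$\delta_{\pm c}$. A Hirota differential equation with even symbol $p$
has the stencil given by $p$ and all its partial derivatives; for the KP
equation the length is six.
\end{example}

\section{The dual variety of an equation}\label{sec:dual}

In this Section, we assume that $\theta$ satisfies an equation on a
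dense stencil $\cD$ of length $k$, and on no proper substencil.

\subsection{The action of the periods}
Define $x(z)\in\cD^*$ by $x(z)(D)=\theta_D(z)$, and let
$\rho(\omega)\in\mathrm{GL}(\cD)$ be multiplication by
$\ee^{\ell_\omega}$. By (\ref{eq:trans}),
\begin{equation}\label{eq:x}
 x(z+\omega)=\exp\big(\ell_\omega(z)-\pi i\,{}^tn\tau n\big)\;
 x(z)\circ\rho(\omega).
\end{equation}

\begin{lemma}\label{lm:F}
The ideal of polynomials vanishing on $x(\CC^g)$ is generated by an
irreducible homogeneous polynomial $F$, which each $\rho(\omega)$
multiplies by a constant.
\end{lemma}

\begin{proof}
The ideal is prime. It has height one, since there is no equation on a
substencil of codimension one. Let $F=F_0+\cdots+F_d$ be a generator,
decomposed into homogeneous parts with $F_d\ne0$. Fix $z$, let $\omega$
be the first column of $\tau$, and apply (\ref{eq:x}) to
$F(x(z+j\omega))=0$. The scalar factor grows like
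$\exp(\pi j^2\operatorname{Im}\tau_{11})$, while $\rho(\omega)^j$ grows
at most exponentially. Hence
$F_d(x(z)\circ\rho(\omega)^j)=O(\ee^{-\epsilon j^2})$ for some
$\epsilon>0$. An exponential polynomial in $j$ with this decay is zero,
so $F_d(x(z))=0$. Therefore $F=F_d$, and the invariance follows from
(\ref{eq:x}).
\end{proof}

Let $G$ be the identity component of the Zariski closure of
$\rho(\Lambda)$, a connected commutative algebraic group. We put
$\Lambda':=\rho^{-1}(G)$ and $A':=\CC^g/\Lambda'$, so that $A'\to A$ is
an isogeny.

The $G$-invariant subspaces of $\cD$ are exactly the substencils.
Indeed, the characters $\chi_b$ with $\delta_b\in\cD$ remain distinct on
$\Lambda'$, so an invariant subspace is the sum of its parts supported
at the points $b$. The part at $b$ is stable under the logarithm of the
unipotent part of $\rho(\omega)$, which is multiplication by
$\ell_\omega-\ell_\omega(b)$. For $\omega\in\Lambda'$, the forms
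$\ell_\omega$ span all linear forms.

For a closed $G$-invariant subset $N\subset\PP(\cD)$, let
\[
 N_A:=(\CC^g\times N)/\Lambda',\qquad
 \omega\cdot(z,\lambda)=(z+\omega,\rho(\omega)^{-1}\lambda).
\]
Then $\PP(\cD)_A$ is a projective bundle over $A'$, and $N_A$ is an
algebraic subset of it. For an irreducible closed
$Y\subset\PP(\cD)_A$, we denote by $X(Y)$ the smallest such $N$ with
$Y\subset N_A$. It is irreducible because $G$ is connected.

\subsection{The graph of the gradient}
Let $\cV\subset\PP(\cD^*)$ be the hypersurface $F=0$, and let
$X\subset\PP(\cD)$ be its dual variety. Then $X$ is $G$-invariant and
$\dim X\le k-2$. The vector
\[
 \lambda(z):=dF(x(z))\in\cD
\]
is not identically zero, and $\lambda(z+\omega)$ is proportional to
$\rho(\omega)^{-1}\lambda(z)$. It therefore defines a rational section
of $X_A\to A'$. Let $\Gamma\subset X_A$ be the closure of its graph.
This is an irreducible projective variety, birational to $A'$, and
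$X(\Gamma)=X$.

Euler's identity and the derivative of $F(x(z))=0$ give, first on the
graph and then on its closure,
\begin{equation}\label{eq:key}
 \theta_\lambda(z)=0,\qquad(\nabla\theta_\lambda)(z)=0
 \qquad\text{for all }(z,\lambda)\in\Gamma .
\end{equation}

\begin{lemma}\label{lm:cut}
Let $Y\subset\PP(\cD)_A$ be irreducible and closed, with $\dim Y>0$ and
$\dim X(Y)>0$. There is an irreducible closed $Y'\subset Y$ such that
\[
 \dim Y'=\dim Y-1,\qquad \dim X(Y')<\dim X(Y).
\]
\end{lemma}

\begin{proof}
The linear span $\cD'$ of $X(Y)$ is a substencil of length at least two.
Choose substencils $\cD'\supset H\supset H'$ of codimension one and two.
Since $X(Y)\not\subset\PP(H)$, it suffices to show that $Y$ meets the
Cartier divisor $\PP(H)_A$ of $\PP(\cD')_A$.

Suppose that it does not. The fibres of $Y\to A'$ are then complete and
affine, hence finite. Take coordinates $s_0,s_1$ on $\cD'/H'$ with
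$H/H'=\{s_0=0\}$. Then $s=s_1/s_0$ is holomorphic on the inverse image
of $Y$ in $\CC^g\times\PP(\cD')$. There are two cases.

If $\cD'/H'$ is supported at two points $b,b'$, we take $s_0,s_1$ to be
eigenvectors. Then $s$ is a section of $P_{\pm(b-b')}$ on $Y$, and it is
non-zero because $X(Y)$ spans $\cD'$. On the normalization of a curve
in $Y$ along which $s\not\equiv0$, this bundle of degree zero is
trivial. This contradicts Lemma \ref{lm:curve}.

If $\cD'/H'$ is supported at one point $b$, then $\omega$ changes $s$
into $s+\ell_\omega(v)$ for a fixed vector $v$. The matrix coefficients
of the module $\cD'/H'$ vanish on the annihilator of $\cD$, so they
belong to $\cD$; thus $\delta_b\circ\partial_v\in\cD$. If $v\neq0$, the
cocycle $\ell_\omega(v)$ is a coboundary on every curve in $Y$, contrary
to Lemma \ref{lm:curve}. If $v=0$, then $s$ is constant on $Y$. In that
case $X(Y)$ lies in an invariant hyperplane of $\cD'$, which is again
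impossible.
\end{proof}

\begin{proposition}\label{prop:descent}
If $Y\subset\Gamma$ is irreducible and closed, and $\dim Y\ge\dim X(Y)$,
then $\Sing\Theta$ is non-empty and
\[
 \dim\Sing\Theta\ \ge\ \dim Y-\dim X(Y).
\]
\end{proposition}

\begin{proof}
Lemma \ref{lm:cut} does not decrease the right-hand side, so we may
assume that $X(Y)$ is a point. This point is fixed by $G$, hence equals
$[\delta_b]$ for some $b$. Then $Y$ embeds in $A'$, and by
(\ref{eq:key}) its image in $A$ lies in $\Sing\Theta_b$.
\end{proof}

\section{The singular locus of the theta divisor}

In this Section, we state the first main result and apply it to the
Toda lattice.

\begin{theorem}\label{thm:sing}
Let $(A,\Theta)$ be a principally polarized abelian variety of dimension
$g$. If $\theta$ satisfies an equation on a dense stencil of length
$k\le g+2$, then $\Theta$ is singular and
\[
 \dim\Sing\Theta\ \ge\ g-k+2 .
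\]
\end{theorem}

\begin{proof}
We pass to a minimal substencil carrying an equation, which is still
dense, and take $Y=\Gamma$ in Proposition \ref{prop:descent}.
\end{proof}

\begin{remark}
If $\Theta$ is smooth, the shortest equations on dense stencils thus
have length exactly $g+3$, as for the Weierstrass equation. The bound is
also attained by hyperelliptic Jacobians ($k=5$), by the other Jacobians
($k=6$), and by general Prym varieties ($k=8$, with the quadrisecant
identity of \cite{BD2}). For a linear relation among $m$ points $\pm a_i$
of the Kummer variety, with all $2a_i$ and $a_i\pm a_j$ $(i\neq j)$
dense, it reads $\dim\Sing\Theta\ge g-2m+2$. This bilinear case is the
one considered in \cite{BD1,D1}.
\end{remark}

For indecomposable $(A,\Theta)$ one has $\dim\Sing\Theta\le g-3$
\cite{EL}. When $g\ge3$, equality holds only for hyperelliptic
Jacobians, by Meng--Popa \cite{MP} and Huang--Jiang
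\cite[Theorem 1.1]{HJ}. Hence we obtain:

\begin{corollary}\label{cor:toda}
For indecomposable $(A,\Theta)$ with $g\ge3$, the following are
equivalent.
\begin{enumerate}
\item $(A,\Theta)$ is the Jacobian of a hyperelliptic curve.
\item For some dense point $c$ and dense direction $v$, the functions
\[
 \partial_v^2\log\theta(z)\qquad\text{and}\qquad
 \frac{\theta(z+c)\,\theta(z-c)}{\theta(z)^2}
\]
are algebraically dependent.
\item $\theta$ satisfies an equation on a dense stencil of length five.
\end{enumerate}
\end{corollary}

\begin{proof}
Equation (\ref{eq:toda}) at a very general point of the curve gives
(1)$\Rightarrow$(2). Clearing denominators gives (2)$\Rightarrow$(3).
Theorem \ref{thm:sing} and the results just quoted give
(3)$\Rightarrow$(1).
\end{proof}

\begin{example}
Following Hirota, \cite[Remark 5.6]{KMP} asks for a Toda lattice with
two space dimensions. The natural bilinear equation,
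\[
 \theta\,\partial_v^2\theta-(\partial_v\theta)^2
 =\kappa\theta^2+\gamma_1\theta_{c_1}\theta_{-c_1}
 +\gamma_2\theta_{c_2}\theta_{-c_2},
\]
has length seven. A theta solution with dense stencil must therefore
have $\dim\Sing\Theta\ge g-5$. Solutions exist in every genus $g\geq3$.
Indeed, let $p+q+r$ be a general divisor of the $g^1_3$ of a
non-hyperelliptic trigonal curve. The tangent vectors at these points
can be scaled so that $v_p+v_q+v_r=0$, and then
$\partial_{v_p}^2=-\partial_{v_p}\partial_{v_q}-\partial_{v_p}\partial_{v_r}$.
Adding two copies of Fay's formula \cite[(39)]{F} gives the equation
with $v=v_p$, $c_1=p-q$ and $c_2=p-r$.
\end{example}

\section{Relations among six translates}

In this Section, we prove the second main result.

\begin{theorem}\label{thm:six}
An indecomposable principally polarized abelian variety $(A,\Theta)$ of
dimension $g\ge5$ is a Jacobian if and only if there is a set
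$B\subset\CC^g$ of six points such that
\begin{enumerate}
\item the differences of distinct points of $B$ are dense, and generate
a subgroup of $A$ of rank at least two;
\item the functions $\theta(z+b)$, $b\in B$, are algebraically
dependent.
\end{enumerate}
\end{theorem}

\subsection{A multiplier ideal}
We shall use the following known results.

\begin{theorem}\label{thm:GV}
Let $(A,\Theta)$ be indecomposable with $g\ge5$. Let
$Z\subsetneq A$ be a non-empty closed subscheme such that
$H^i(A,\cI_Z(2\Theta)\otimes P)=0$ for all $i>0$ and all
$P\in\Pic^0(A)$.
\begin{enumerate}
\item[{\rm(a)}] $Z$ is integral and geometrically nondegenerate, and
$\cI_Z(\Theta)$ satisfies generic vanishing.
\item[{\rm(b)}] If $Z$ has codimension two or three, then $(A,\Theta)$
is the Jacobian of a curve or the intermediate Jacobian of a smooth
cubic threefold.
\end{enumerate}
\end{theorem}

Part (a) is proved in \cite{MP} and \cite[Theorem 1.3]{HJ}. Given (a),
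part (b) is due to \cite{PP} in codimension two. In codimension three it
is due to \cite{CMPS} for $g=5$ and to \cite{Ch} for $g\geq6$.

Let $b_1,b_2,b_3$ be points with dense differences. For rational $s$ put
\[
 E_s:=(\tfrac23+s)\,\Theta_{b_1}+(\tfrac23-s)\,\Theta_{b_2}
 +\tfrac23\,\Theta_{b_3}.
\]
On a fixed log resolution, the coefficients of the pull-back of $E_s$
are affine functions of $s$. Hence the multiplier ideal $\cJ(E_s)$
\cite[Ch.~9]{L} is independent of $s$ on a small interval
$0<s<\epsilon<1/3$. Let $Z(b_1,b_2,b_3)$ be the subscheme that it
defines. It is empty or has codimension at least two, because the
coefficients of $E_s$ are less than one.

\begin{proposition}\label{prop:vanishing}
For $Z=Z(b_1,b_2,b_3)$ we have $H^i(A,\cI_Z(2\Theta)\otimes P)=0$ for
all $i>0$ and $P\in\Pic^0(A)$.
\end{proposition}

\begin{proof}
Let $\Sigma\subset A$ be the set of $u$ such that
$\cI_Z(2\Theta)\otimes P_u$ has higher cohomology. Put
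$\beta_s:=\frac23(b_1+b_2+b_3)+s(b_1-b_2)$. The line bundle
$\cO_A(2\Theta)\otimes P_{\beta_s}$ is $\QQ$-linearly equivalent to
$E_s$. By the cyclic covering construction,
$\cI_Z(2\Theta)\otimes P_{\beta_s}$ is thus a direct summand of
$\pi_*\omega_M$ for a generically finite map $\pi:M\to A$ with $M$
smooth and projective. The theorems of Green--Lazarsfeld and Simpson
\cite{GL,Si} (see also \cite{Bu}) now show that $\Sigma-\beta_s$ is a
finite union of torsion translates of proper abelian subvarieties.

The set $\Sigma$ does not depend on $s$. If one of its components were a
translate of $A_1\neq A$, then $\beta_s-\beta_{s'}=(s-s')(b_1-b_2)$ would
be torsion modulo $A_1$ for two different rational values $s,s'$. Since
$b_1-b_2$ is dense, $\Sigma$ must be empty.
\end{proof}

It remains to find three points of $B$ for which $Z$ is large enough.

\subsection{Planes in the dual variety}
In this subsection and the next, $B$ is as in Theorem \ref{thm:six}, and
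we assume that
\begin{equation}\label{eq:g-4}
 \dim\Sing\Theta=g-4 .
\end{equation}
By Theorem \ref{thm:sing} no five of the translates are dependent, so
Section \ref{sec:dual} applies to the span $\cD$ of the $\delta_b$. We
write $\lambda=\sum\lambda_b\delta_b$. The group $G$ is a diagonal torus,
acting on $\delta_b$ by a character which we still call $\chi_b$.
Proposition \ref{prop:descent} gives
\begin{equation}\label{eq:bound}
 \dim Y\le g-4+\dim X(Y)\qquad\text{for all irreducible closed }
 Y\subset\Gamma .
\end{equation}
In particular, $X$ is a hypersurface in $\PP^5$.

Let $\cT=(\CC^g\times G)/\Lambda'$, where
$\omega\cdot(z,\gamma)=(z+\omega,\rho(\omega)^{-1}\gamma)$. This
principal $G$-bundle over $A'$ is algebraic, being a product of
$\CC^*$-bundles. On the irreducible variety
$\hat\Gamma:=\Gamma\times_{A'}\cT$ we have the dominant equivariant
morphism
\[
 f:\hat\Gamma\to X,\qquad (z,\lambda,\gamma)\mapsto\gamma^{-1}\lambda .
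\]
Applying (\ref{eq:bound}) over the closure of each orbit, we see that
all fibres of $f$ have dimension at most $\dim\hat\Gamma-4$. Thus $f$ is
equidimensional. Consequently, if $N\subset X$ is invariant and
irreducible, a component $Y$ of $\Gamma\cap N_A$ with $X(Y)=N$ has
dimension exactly $g-4+\dim N$.

\begin{lemma}\label{lm:plane}
Suppose that $X$ contains the plane
$L=\PP\langle\delta_{b_1},\delta_{b_2},\delta_{b_3}\rangle$. Let $Y$ be
a component of $\Gamma\cap L_A$ with $X(Y)=L$. Then the image $W$ of $Y$
in $A$ lies in $Z(b_1,b_2,b_3)$.
\end{lemma}

\begin{proof}
Put $\hat x=x(z)\circ\gamma$ and $\hat\lambda=\gamma^{-1}\lambda$. Since
$F(\hat x)=0$ on $\CC^g\times G$, we have
$\langle\hat\lambda,\hat x\rangle=0$ and
$\langle\hat\lambda,d\hat x\rangle=0$ at all points of $\hat\Gamma$.
Hence $\langle d\hat\lambda,\hat x\rangle=0$ along the inverse image of
$Y$. This inverse image dominates $L$, so $\hat x$ annihilates $L$
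there. In other words, the three functions $\theta_{b_i}$ vanish on $W$.

Let $r$ be the rank of their gradients at a general point of $W$, and
let $q$ be the codimension of $W$. By (\ref{eq:key}), a general fibre of
$Y\to W$ has dimension at most $2-r$. As $\dim Y=g-2$, we get
$q+r\le4$.

At a general point of $W$, choose local equations $y_1,\ldots,y_q$ of
$W$ such that $y_1,\ldots,y_r$ are among the $\theta_{b_i}$. Each
$\theta_{b_i}$ then belongs to $(y_1,\ldots,y_r)+\cI_W^2$. Give weight
two to $y_1,\ldots,y_r$ and weight one to the other $y_j$. The resulting
monomial valuation has log discrepancy $q+r\le4$. It takes a value at
least two on each $\theta_{b_i}$, hence at least four on $E_s$.
Therefore $\cJ(E_s)$ is non-trivial along $W$.
\end{proof}

Let $\Delta$ be the convex hull of the six distinct characters $\chi_b$
in the real character space of $G$; we identify $b$ with $\chi_b$. A
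relation among the characters $\chi_b/\chi_{b'}$ gives a relation modulo
torsion among the differences $b-b'$ in $A$. Hence $\dim\Delta\ge2$. For
a vertex $a$ of $\Delta$, let $S_a$ be the image in $A$ of
$\Gamma\cap\{[\delta_a]\}_A$.

\begin{lemma}\label{lm:vertex}
If $X$ contains the plane $L$ of Lemma \ref{lm:plane}, and
$a\in\{b_1,b_2,b_3\}$ is a vertex of $\Delta$, then
$S_a\subset Z(b_1,b_2,b_3)$.
\end{lemma}

\begin{proof}
Since $a$ is a vertex, a one-parameter subgroup of $G$ gives a positive
grading to the coordinate ring of $X\cap\{\lambda_a\ne0\}$. Its
normalization is again a positively graded domain. So the normalization
$X^\nu$ of $X$ has only one point over $[\delta_a]$. Choose a surface
$L'\subset X^\nu$ mapping onto $L$; it contains that point.

The normalization of $\hat\Gamma$ is equidimensional over the normal
variety $X^\nu$. By Chevalley's criterion \cite[14.4.4]{EGA} this
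morphism is universally open, so every component of the inverse image of
$L'$ dominates $L'$. Thus every point of $f^{-1}([\delta_a])$ lies on a
component of $f^{-1}(L)$ which dominates $L$, and Lemma \ref{lm:plane}
applies.
\end{proof}

\subsection{The edges of the polytope $\Delta$}
We call an edge $[a,a']$ of $\Delta$ \emph{good} if $X$ contains
$\PP\langle\delta_a,\delta_{a'},\delta_b\rangle$ for some third point
$b\in B$, and \emph{bad} otherwise.

\begin{lemma}\label{lm:good}
If $\dim\Delta\ge3$, every edge is good. If $\dim\Delta=2$, at most two
edges are bad.
\end{lemma}

\begin{proof}
The monomials $\prod\lambda_b^{u_b}$ in the equation of $X$ have the
same degree and the same character. They therefore have a common
barycentre $\sum u_b\chi_b/\sum u_b$, which we take as the origin. Every
variable occurs in the equation, since otherwise biduality would put
$\cV$ in a coordinate hyperplane. Hence the origin lies in the relative
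interior of $\Delta$.

If the triangle $aa'b$ does not contain the origin, no monomial is
supported on its vertices, and $X$ contains the corresponding plane. So
for a bad edge $e=[a,a']$, the origin lies in all four triangles $aa'b$.
When $\dim\Delta\ge3$ two of these triangles meet only along $e$, and
this is impossible.

Let $\dim\Delta=2$, and let $K_e$ be the cone spanned by $e$. If $e$ is
bad, the four points other than its endpoints lie in $-K_e$. If two
disjoint edges $e,e'$ were bad, then $-K_{e'}\subset K_e$, and the two
remaining points would lie in $K_e\cap-K_e=\{0\}$. So any two bad edges
meet, and three bad edges would bound a triangle. Their cones meet only
at the origin, so the three remaining points would coincide.
\end{proof}

Take a point of $\Gamma$ at which $\Gamma\to A'$ is an isomorphism and
all $\lambda_b$ are non-zero. Let $O$ be the $G$-orbit of the
corresponding $[\lambda]$. The orbits $O_\Phi$ in the toric variety
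$\overline O$ correspond to the faces $\Phi$ of $\Delta$. One has
$\dim O_\Phi=\dim\Phi$, and $\lambda_b\ne0$ on $O_\Phi$ exactly when
$b\in\Phi$. We call $\Phi$ \emph{active} if there is an irreducible
closed $Y\subset\Gamma$, generically finite over its image in $A$, with
\[
 X(Y)=\overline{O_\Phi},\qquad \dim Y=g-4+\dim\Phi .
\]
A component of $\Gamma\cap\overline O_A$ through the chosen point shows
that $\Delta$ is active.

\begin{lemma}\label{lm:active}
\begin{enumerate}
\item[{\rm(a)}] There is an active edge. If $\dim\Delta=2$, there are at
least three.
\item[{\rm(b)}] If $[a,a']$ is active, then $S_a\cup S_{a'}$ is
non-empty, and it is not contained in an irreducible subvariety of
dimension at most $g-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi$ be an active face of positive dimension, with $Y$ as above.
In the normalization $Y^\nu$, cut out a smooth irreducible curve $C$ by
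pulling back general very ample divisors of $A$. This curve avoids the
divisors contracted by $Y^\nu\to A$. By (\ref{eq:bound}), it also avoids
the locus over the faces of $\Phi$ of codimension at least two. Each
point of $C$ over the boundary of $O_\Phi$ therefore lies on a
non-contracted divisor and over the orbit of a facet of $\Phi$. This
facet is active, again by (\ref{eq:bound}).

For distinct $b,b'\in\Phi$, the quotient $\lambda_b/\lambda_{b'}$ is a
rational section of $P_{\pm(b-b')}$ on $Y$. Its zeros and poles lie over
the boundary of $O_\Phi$. By Lemma \ref{lm:curve} its divisor on $C$ is
non-zero, so $\Phi$ has an active facet. By induction there is an active
edge.

Now let $\Phi=\Delta$ have dimension two. At a point of $C$ over an edge
$e$, the function $b\mapsto\ord\lambda_b$ is affine on $\Delta$ and
attains its minimum exactly on $e$. Its linear part is thus a positive
multiple of the inner normal $n_e$. The sections
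$\lambda_b/\lambda_{b'}$ have degree zero, so a positive combination of
the normals which occur is zero. This excludes a single edge. If only
two edges occurred they would be parallel, and for the endpoints $a,a'$
of one of them $\lambda_a/\lambda_{a'}$ would have no zero or pole on
$C$. This proves (a).

For (b), let $\Phi=[a,a']$, so that $\dim Y=g-3$. The divisor of
$\lambda_a/\lambda_{a'}$ on $Y^\nu$ is non-zero and lies over
$S_a\cup S_{a'}$. Suppose that this set is contained in an irreducible
subvariety $S$ of dimension at most $g-4$. The push-forward of the
divisor to $A$ is then zero or a multiple of the cycle $S$. It has
degree zero, because $P_{a-a'}$ is numerically trivial, so it is the
zero cycle. Intersecting with the divisors which define $C$, we obtain
$\alpha_\nu(a-a')=0$ for $\nu:C\to A$. This contradicts
Lemma \ref{lm:curve}.
\end{proof}

\subsection{Conclusion of the proof}

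\begin{proof}[Proof of Theorem \ref{thm:six}]
On a Jacobian, Fay's identity \cite{F} gives (\ref{eq:trisecant}) with
\[
 2a_1=p+q-r-s,\qquad 2a_2=p-q+r-s,\qquad 2a_3=p-q-r+s,
\]
for points $p,q,r,s$ of the curve, lifted to $\CC^g$. For very general
points, $B=\{\pm a_1,\pm a_2,\pm a_3\}$ satisfies (1) and (2).

Conversely, let $B$ be given. By Theorem \ref{thm:sing},
$\dim\Sing\Theta\ge g-4$. If the inequality is strict, $(A,\Theta)$ is a
hyperelliptic Jacobian by \cite{EL,MP,HJ}. So we may assume
(\ref{eq:g-4}).

By Lemmas \ref{lm:good} and \ref{lm:active}(a), some edge $[a,a']$ is
both good and active. Choose $b$ such that
$\PP\langle\delta_a,\delta_{a'},\delta_b\rangle\subset X$, and put
$Z=Z(a,a',b)$. By Lemma \ref{lm:vertex}, $Z$ contains the non-empty set
$S_a\cup S_{a'}$. By Proposition \ref{prop:vanishing} and Theorem
\ref{thm:GV}(a), $Z$ is irreducible. Lemma \ref{lm:active}(b) then gives
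$\dim Z\ge g-3$, so $Z$ has codimension two or three and Theorem
\ref{thm:GV}(b) applies. The theta divisor of the intermediate Jacobian
of a cubic threefold has dimension four and a single singular point
\cite{Be}, which (\ref{eq:g-4}) excludes. Hence $(A,\Theta)$ is a
Jacobian.
\end{proof}

\begin{remark}
We close with the limits of these results.
\begin{enumerate}
\item Torsion steps, which give the periodic Toda solutions of
\cite{KMP}, are excluded by the density hypothesis. In particular,
Theorem \ref{thm:six} does not contain Krichever's theorem, which needs
no such hypothesis.
\item For a stencil of length six which contains derivatives, or whose
steps generate a group of rank one, we have proved only the bound of
Theorem \ref{thm:sing}.
\item Theorem \ref{thm:six} identifies the abelian variety. We have not
shown that the relation itself must be the trisecant identity.
\end{enumerate}
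\end{remark}

\end{document}
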